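\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\AI}{\mathrm{AI}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\one}{\mathbf 1}

\title[Dihedral base change and Artin's conjecture]{Dihedral base change for $\GL_n$ and four-dimensional solvable Artin representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

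\begin{abstract}
We prove base change and automorphic induction for $\GL_n$, for all $n$, along every extension of number fields of odd prime degree with dihedral Galois closure. This includes all non-normal cubic extensions. We deduce the strong Artin conjecture for every irreducible four-dimensional representation with solvable image, with the possible exception of one projective image. We also deduce it, in every dimension, for extensions of elementary abelian $2$-groups by nilpotent groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a number field. An Artin representation $\rho:\Gal(\bar F/F)\to\GL_n(\C)$ is \emph{automorphic} if some isobaric automorphic representation of $\GL_n(\A_F)$ has Satake parameter $\rho(\mathrm{Fr}_v)$ at almost every place $v$. The strong Artin conjecture says that this always holds. For irreducible nontrivial $\rho$, it implies that $L(s,\rho)$ is entire.

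\subsection*{Previous results}
The conjecture is known for nilpotent image \cite{AC}, and for solvable image in dimension two \cite{La1,Tu}. The solvable three-dimensional case was recently completed by Wang \cite{Wa}, following \cite{JPSS1,Lap,Ga}; Wang also treats primitive solvable representations of dimension six. An irreducible four-dimensional $\rho$ with solvable image is known to be automorphic in the following cases.
\begin{itemize}
\item It is induced from a quadratic extension \cite{La1,Tu,AC}.
\item Its image lies in $\mathrm{GO}_4(\C)$ (Ramakrishnan \cite{R1}).
\item Its image lies in $\mathrm{GSp}_4(\C)$ and its projective image is $2^4\rtimes C_5$ (Martin \cite{M1}).
\item It is induced from a character of a quartic extension whose Galois closure has group $A_4$ (Martin \cite{M2} in special cases, Wang \cite{Wa} in general).
\end{itemize}
Three families remain (see \S\ref{s:artin} and \cite{M3}), and to my knowledge all three were open:
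\begin{itemize}
\item[(a)] $\rho$ is induced from a character of a quartic extension whose Galois closure has group $S_4$;
\item[(b)] $\rho$ is primitive with projective image $2^4\rtimes D_{10}$;
\item[(c)] $\rho$ is primitive with projective image $2^4\rtimes F_{20}$.
\end{itemize}
Here $2^4$ is elementary abelian, $D_{10}$ is dihedral of order $10$, $F_{20}$ is the Frobenius group of order $20$, and the actions are faithful. Families (b) and (c) are the two symplectic cases lying above Martin's.

\subsection*{New results}
We settle (a) and (b).

\begin{mainthm}\label{A}
Let $F$ be any number field, and let $\rho:\Gal(\bar F/F)\to\GL_4(\C)$ be irreducible with solvable image. Then $\rho$ is automorphic, and so $L(s,\rho)$ is entire, except possibly when $\rho$ is primitive with projective image $2^4\rtimes F_{20}$. In that case $\rho$ becomes automorphic over a quadratic extension of $F$.
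\end{mainthm}

Family (c) over $F$ itself is not settled here. The main ingredient in Theorem \ref{A} is a new case of functoriality. Write $t(\pi_v)$ for a Satake parameter. For $\pi$ over $F$, and $\tau$ over a finite extension $K$ of $F$, put
\[
P(\pi_v,Z)=\det(1-t(\pi_v)Z),\qquad
P(\tau_v,Z)=\prod_{w\mid v}\det\bigl(1-t(\tau_w)Z^{f(w/v)}\bigr).
\]

\begin{mainthm}\label{B}
Let $K/F$ be an extension of number fields of odd prime degree $\ell$ whose Galois closure has dihedral group of order $2\ell$. Let $n,m\ge1$.
\begin{enumerate}
\item[(i)] For every cuspidal representation $\pi$ of $\GL_n(\A_F)$ there is an isobaric representation $\pi_K$ of $\GL_n(\A_K)$ with $t(\pi_{K,w})=t(\pi_v)^{f(w/v)}$ for almost all $v$ and all $w\mid v$.
\item[(ii)] For every cuspidal representation $\tau$ of $\GL_m(\A_K)$ there is an isobaric representation $\AI_{K/F}(\tau)$ of $\GL_{m\ell}(\A_F)$ with $P(\AI_{K/F}(\tau)_v,Z)=P(\tau_v,Z)$ for almost all $v$.
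\end{enumerate}
\end{mainthm}

For $\ell=3$, the cases $m=1$ and $n\le3$ come from the work of Jacquet, Piatetski-Shapiro and Shalika \cite{JPSS1,JPSS2}. Harris \cite{Ha} obtained non-Galois induction of certain regular algebraic characters of CM fields, using Galois representations. Theorem \ref{B} has no restriction on the rank, the base field or the local components.

\begin{mainthm}\label{C}
An Artin representation of any dimension is automorphic if its image has a nilpotent normal subgroup with elementary abelian $2$-group as quotient. In particular, this holds if the image is supersolvable of order $2^a3^b$.
\end{mainthm}

\subsection*{Method}
Let $L$ be the Galois closure of $K/F$, and let $E/F$ be its quadratic subextension. Cyclic descent of $\AI_{L/E}(\tau_L)$ gives a candidate for $\AI_{K/F}(\tau)$. At places inert in $E$, however, it determines each Satake eigenvalue only up to sign. By work of Jacquet and of Feigon, Lapid and Offen, unitary periods detect these signs.

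We twist the relative trace formula for two unitary periods on $\GL_{m\ell}/E$ by the character $\theta$ of $L/E$. The stabilizers of elliptic orbits are tori attached to fields $M$ of degree $m\ell$ over $F$, and $\theta$ is trivial on such a torus exactly when $M$ contains $K$. The surviving orbits are those of the untwisted formula for $\GL_m$ and $L/K$. At inert places the required fundamental lemma is an elementary lattice count. This proves (ii) under two local conditions, which a converse theorem then removes. The passage to Artin representations is in the spirit of Tunnell \cite{Tu}.

\section{Conventions}

Cuspidal representations are unitary. We freely use the local Langlands correspondence \cite{HT}, and strong multiplicity one for isobaric representations \cite{JS}. We also use the following results of \cite[Ch.~3]{AC}, for a cyclic extension $k'/k$ of prime degree with associated character $\chi$.
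\begin{itemize}
\item Base change and automorphic induction exist, and base change is compatible with local parameters at all places \cite[Lemma VII.2.6]{HT}.
\item A Galois-invariant cuspidal representation over $k'$ has a cuspidal descent, unique up to twisting by powers of $\chi$.
\item If $\Pi$ is cuspidal over $k'$ and not invariant, then $\AI_{k'/k}(\Pi)$ is cuspidal. It is the unique descent of the isobaric sum of the conjugates of $\Pi$.
\item Every cuspidal $\pi$ over $k$ arises in one of these two ways. It arises in the second way exactly when $\pi\otimes\chi\simeq\pi$.
\end{itemize}

For $K/F$ as in Theorem \ref{B}, keep the notation $E$ and $L=KE$, and write $\ell=2r+1$. Let $\eta$ be the character of $E/F$. Let $\theta$ be a character of order $\ell$ of $\A_E^\times/E^\times$ defining $L$. A bar denotes conjugation for $E/F$ and for $L/K$. Since $L/F$ is dihedral,
\[
\theta(\bar z)=\theta(z)^{-1}.
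\]
A place of $F$ is called \emph{split} or \emph{inert} according to its behaviour in $E$. If $v$ is inert and unramified in $L$, its Frobenius is a reflection. Hence
\begin{equation}\label{e:inert}
K_v\simeq F_v\times E_v^{\,r},\qquad L_v\simeq E_v^{\,\ell},\qquad \theta_v=1.
\end{equation}
We shall also use
\begin{equation}\label{e:perm}
\Ind_K^F1=1\oplus\bigoplus_{j=1}^r\Ind_E^F\theta^j.
\end{equation}

\section{Unitary periods}\label{s:periods}

In this section $E/F$ is any everywhere unramified quadratic extension of totally imaginary fields in which the places above $2$ split. Put $\A=\A_F$ and $G=\mathrm{Res}_{E/F}\GL_n$. Let $X$ be the variety of invertible Hermitian matrices, with action $x\cdot g={}^t\bar gxg$. Let $A\simeq\mathbb R_{>0}$ be the group of positive scalars, embedded diagonally at infinity. Put $[G]=A\,G(F)\backslash G(\A)$. For $\Phi\in C_c^\infty(X(\A))$ define
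\[
\Theta_\Phi(g)=\int_A\sum_{x\in X(F)}\Phi(x\cdot ag)\,da .
\]
This function has uniform moderate growth on $[G]$. In our applications it is cuspidal, hence rapidly decreasing, and we assume this below. For a cuspidal $\Pi\subset L^2([G])$, let $\Theta_\Phi^\Pi$ be the projection of $\Theta_\Phi$ to the complex conjugate space $\overline\Pi$. It represents the linear form $\varphi\mapsto\int_{[G]}\Theta_\Phi\varphi$ on $\Pi$.

Fix $x_0\in X(F)\cap\GL_n(\OO_E)$, with adjoint involution $g\mapsto g^\dagger$. At a split place $v$, choose $w\mid v$ and use the coordinates $z=(x_0^{-1}x)_w$ and $(g_1,g_2)=(g_w,(g^\dagger)_w^{-1})$. Then
\begin{equation}\label{e:coord}
X_v=\GL_n(F_v),\qquad G_v=\GL_n(F_v)^2,\qquad z\cdot g=g_2^{-1}zg_1 .
\end{equation}
For $\phi$ in the spherical Hecke algebra of $\GL_n(F_v)$, write $\hat\phi(\pi_v)$ for its eigenvalue on an unramified $\pi_v$.

At any finite $v$, let $\one_{v,k}$ be the characteristic function of the set of $x\in X_v$ with integral entries and $v(\det x)=k$. At split places, Tamagawa's identity gives
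\begin{equation}\label{e:tam}
\sum_{k\ge0}q_v^{-k(n-1)/2}\,\hat\one_{v,k}(\pi_v)Z^k=P(\pi_v,Z)^{-1}.
\end{equation}
At inert places we take \eqref{e:tam} as the definition of $\hat\one_{v,k}(\pi_v)$.

\begin{prop}\label{p:period}
Let $S$ be a finite set of split places containing the archimedean ones. Let $\Phi=\Phi_S\otimes\bigotimes_{v\notin S}\Phi_v$, where $\Phi_v$ is spherical for split $v\notin S$, and $\Phi_v=\one_{v,k_v}$ for inert $v$. Put $\Phi^0=\Phi_S\otimes\bigotimes_{v\notin S}\one_{v,0}$.

Then $\Theta^\Pi_\Phi=0$ unless $\Pi=\pi_E$ with $\pi$ unramified outside $S$. In that case
\begin{equation}\label{e:lambda}
\Theta_\Phi^\Pi=\lambda_\Pi(\Phi)\,\Theta_{\Phi^0}^\Pi,\qquad
\lambda_\Pi(\Phi)=\frac12\Bigl(\prod_{v\notin S}\hat\Phi_v(\pi_v)+\prod_{v\notin S}\hat\Phi_v(\pi_v\otimes\eta_v)\Bigr).
\end{equation}
Moreover, there is a constant $c_\Pi>0$ such that, for all $\Phi_S$ and $\Psi_S$,
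\begin{equation}\label{e:HS}
\langle\Theta^\Pi_{\Phi^0},\Theta^\Pi_{\Psi^0}\rangle=c_\Pi\tr\bigl(\pi_S(\Psi_S)^*\pi_S(\Phi_S)\bigr).
\end{equation}
\end{prop}

\begin{proof}
We use three published results.

\smallskip
(P1) \cite[Theorem 10.2 and the introduction]{FLO}. If $\Pi$ has a nonzero period over a unitary group $G_x$, $x\in X(F)$, then $\Pi$ is a base change. If $\Pi=\pi_E$, there are nonzero families $(\alpha_{v,x})_{x\in X_v}$ of linear forms on the Whittaker models of the $\Pi_v$, attached to the $\pi_v$, with $\alpha_{v,x\cdot g}=\alpha_{v,x}\circ\Pi_v(g)$. For every $x\in X(F)$ and every $\varphi\in\Pi$ with Whittaker function $\prod W_v$,
\[
\int_{G_x(F)\backslash G_x(\A)}\varphi(h)\,dh=2\prod_v\alpha_{v,x}(W_v).
\]
The product is regularized by a partial $L$-value $L(1,\pi\times\pi^\vee\otimes\eta)$, which is finite and nonzero.

\smallskip
(P2) \cite{FLO}; see also \cite[\S1.1]{BP}. Put $\alpha_v(\Phi_v)=\int_{X_v}\Phi_v(x)\alpha_{v,x}\,dx$. The families in (P1) are characterized by the Bessel identities
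\[
\sum_W\alpha_v(\Phi_v)(W)\,W^\vee(1)=\sum_{W'}(\pi_v(f)W')(w_0)\,W'^\vee(1).
\]
These hold whenever $\Phi_v$ and $f\in C_c^\infty(\GL_n(F_v))$ have matching Kloosterman integrals. The sums run over dual bases of Whittaker functions for $\Pi_v$ and for $\pi_v$, and $w_0$ is the long Weyl element.

\smallskip
(P3) \cite{Ja}. Suppose $v$ is inert and odd, and the additive character is unramified at $v$. Then the characteristic functions of the integral Hermitian matrices and of $M_n(\OO_v)$ have matching Kloosterman integrals.

\smallskip
We may take the additive character to be unramified at every inert place. Indeed, the class of the different of $F$ is a square by Hecke's theorem, so any prime in this class splits in $E$.

Let $v$ be inert. A Kloosterman integral involves matrices of a single determinant. So by (P3), $\one_{v,k}$ matches the characteristic function of $\{g\in M_n(\OO_v):v(\det g)=k\}$. For this pair only the spherical vectors contribute to (P2), and spherical Whittaker functions are nonzero at $1$. Tamagawa's identity therefore gives
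\begin{equation}\label{e:local}
\alpha_v(\one_{v,0})\ne0,\qquad
\alpha_v(\one_{v,k})=\epsilon^k\,\hat\one_{v,k}(\pi_v)\,\alpha_v(\one_{v,0}).
\end{equation}
The sign $\epsilon$ is independent of $v$. It allows for the two usual normalizations of the transfer factor, which differ by a power of $\eta_v\circ\det$.

Let $v$ be split. In the coordinates \eqref{e:coord} we have $\Pi_v=\pi_v\boxtimes\pi_v^\vee$. By Schur's lemma, $\alpha_v(\Phi_v)$ is a fixed nonzero multiple of
\begin{equation}\label{e:schur}
a\otimes b\mapsto\langle\pi_v(\Phi_v)a,b\rangle .
\end{equation}

By the Hasse principle for Hermitian forms, the $G(F)$-orbits in $X(F)$ correspond bijectively to the $G(\A)$-orbits in $\{x\in X(\A):\eta(\det x)=1\}$. On the support of $\Phi$ we have $\eta(\det x)=(-1)^{\sum k_v}$. If $\sum k_v$ is odd, both $\Theta_\Phi$ and $\lambda_\Pi(\Phi)$ vanish. If it is even, unfolding and (P1) give
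\[
\int_{[G]}\Theta_\Phi\varphi=c\prod_v\alpha_v(\Phi_v)(W_v)
\]
with a fixed $c\neq0$, and the signs $\epsilon^{k_v}$ cancel. Now \eqref{e:lambda} and \eqref{e:HS} follow from \eqref{e:local} and \eqref{e:schur}. The vanishing statement follows from (P1) and the fact that $\Theta_\Phi$ is spherical outside $S$.
\end{proof}

\section{The comparison of trace formulas}\label{s:comp}

Return to the dihedral setting. Fix $m\ge1$ and put $N=m\ell$.

Call a finite place $u$ of $F$ \emph{auxiliary} if it splits in $E$, has residue characteristic greater than $N$, and $K_u/F_u$ is an unramified field extension. By Chebotarev's theorem there are infinitely many such places. A supercuspidal representation of $\GL_m(K_u)$ is \emph{regular} if it is not invariant under $\Gal(K_u/F_u)$. Regularity is preserved by unramified twists. Unitary regular supercuspidals exist: take the parameter induced from a tame unitary character of the unramified extension of $F_u$ of degree $N$ that is faithful on the multiplicative group of the residue field.

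If a cuspidal $\tau$ is regular supercuspidal at an auxiliary place, then $\tau_L$ is cuspidal and is not invariant under $\Gal(L/E)$. Hence $\AI_{L/E}(\tau_L)$ is cuspidal.

\begin{prop}\label{p:core}
Assume that $F$ is totally imaginary and $L/F$ is everywhere unramified. Let $S=S_0\sqcup U$ be a finite set of places such that:
\begin{itemize}
\item $S_0$ contains the archimedean places and those of residue characteristic at most $N$, and all its members split completely in $L$;
\item $U$ consists of at least two auxiliary places.
\end{itemize}
Let $\tau$ be a cuspidal representation of $\GL_m(\A_K)$, unramified outside $S$ and regular supercuspidal at each place of $U$. Then $\AI_{L/E}(\tau_L)$ has a descent $\pi$ to $F$ with $P(\pi_v,Z)=P(\tau_v,Z)$ at every inert place $v$.
\end{prop}

The proof occupies the rest of this section. After twisting by $|\det|^{it}$, we assume that the central character of $\tau$ is trivial on $A$.

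\subsection{Orbital integrals}
Let $\sigma$ generate $\Gal(L/E)$. Since $L/E$ is unramified of odd degree, $a_1\wedge\dots\wedge a_\ell\mapsto\det(\sigma^ia_j)$ is an isomorphism $\bigwedge^\ell\OO_L\to\OO_E$. So $\OO_L$ is free over $\OO_E$. We identify $V=L^m$ with $E^N$ in such a way that $\OO_L^m=\OO_E^N$.

Let $G,X$ be the objects of \S\ref{s:periods} for $E/F$ in rank $N$. Let $G',X'$ be those for $L/K$ in rank $m$, regarded over $F$. Then $G'\subset G$, and $y\mapsto\tr_{L/E}\circ\, y$ embeds $X'$ in $X$. The image consists of the forms for which the elements of $K$ are self-adjoint. As base forms we take the standard form $y_0$ and its trace $x_0$, which is unimodular. At finite places, $G(\OO_v)$ and $G'(\OO_v)$ are given volume one.

For $y=(y_1,y_2)\in X'_v\times X'_v$, put $x_i=\tr y_i$ and $\gamma=y_2^{-1}y_1=x_2^{-1}x_1$. Determinants and characteristic polynomials of $\gamma$ are taken on $V_v$ over $E_v$; they are defined over $F_v$. Call $y$ \emph{regular} if this characteristic polynomial is separable. The stabilizers of $y$ in $G$ and in $G'$ are then the same torus $T$.

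Over an algebraic closure, the action of $L$ splits $V$ into $\ell$ blocks of dimension $m$. Let $D(\gamma)=\prod(\alpha-\beta)$, the product over ordered pairs of eigenvalues of $\gamma$ from different blocks. Put
\begin{align*}
\Delta_v(\gamma)&=|D(\gamma)|_v^{1/2}\,|\det\gamma|_v^{-(N-m)/2},\\
O_v(y)&=\int_{T_v\backslash G_v}\Phi_v(x_1\cdot g)\overline{\Psi_v(x_2\cdot g)}\,\theta_v(\det g)\,dg,\\
O'_v(y)&=\int_{T_v\backslash G'_v}\Phi'_v(y_1\cdot g)\overline{\Psi'_v(y_2\cdot g)}\,dg .
\end{align*}
We say that $(\Phi_v,\Psi_v)$ \emph{matches} $(\Phi'_v,\Psi'_v)$ if $\Delta_v(\gamma)O_v(y)=O'_v(y)$ for all regular $y$. At archimedean places we allow finite sums of pairs, and suppress these sums from the notation.

\subsection{Inert places}
Let $\one'_{v,k}$ be the characteristic function of the integral $y\in X'_v$ with $v(\Nm_{K/F}\det_L y)=k$.

\begin{lemma}\label{l:FL}
For inert $v$ and $k\ge0$, the pair $(q_v^{-k(N-1)/2}\one_{v,k},\,\one_{v,0})$ matches $(q_v^{-k(m-1)/2}\one'_{v,k},\,\one'_{v,0})$.
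\end{lemma}

\begin{proof}
Both orbital integrals vanish unless $v(\det\gamma)=k$, so assume this. Let $\mathcal L$ be the set of $\OO_{E_v}$-lattices $\Lambda\subset V_v$ that are self-dual for $x_2$ and satisfy $\gamma\Lambda\subset\Lambda$. Let $\mathcal L'\subset\mathcal L$ consist of the $\OO_{L_v}$-stable ones.

Omit the scalar factors from the test functions for the moment. Since $\theta_v=1$ and $L/E$ is unramified, the two orbital integrals are the sums of $\vol(\mathrm{Stab}_{T_v}\Lambda)^{-1}$ over $T_v\backslash\mathcal L$ and over $T_v\backslash\mathcal L'$. It suffices to construct a $T_v$-equivariant map $\mathcal L\to\mathcal L'$ all of whose fibres have $|D(\gamma)|_v^{-1/2}$ elements. The scalar factors then account for $|\det\gamma|_v^{-(N-m)/2}=q_v^{k(N-m)/2}$.

By \eqref{e:inert}, $V_v=\bigoplus_{j=-r}^rV_j$ under $L_v$. Here $\gamma$ preserves each $V_j$, and we number the summands so that $x_2$ pairs $V_j$ with $V_{-j}$. Let $\gr_j\Lambda$ be the projection of $\Lambda\cap V_{\ge j}$ to $V_j$. Since $V_{\ge j}^\perp=V_{>-j}$, the lattice $\gr\Lambda=\bigoplus\gr_j\Lambda$ is self-dual when $\Lambda$ is. This gives an equivariant map $\gr:\mathcal L\to\mathcal L'$.

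Fix $\Lambda'\in\mathcal L'$. Let $\mathcal N$ be the unipotent radical of the stabilizer of the flag $(V_{\ge j})$ in the unitary group of $x_2$. The unitary group is transitive on self-dual lattices. By the Iwasawa decomposition, the self-dual lattices with associated graded lattice $\Lambda'$ are therefore the $\nu\Lambda'$ with $\nu\in\mathcal N$. Give the stabilizer of $\Lambda'$ in $\mathcal N$ volume one. The fibre over $\Lambda'$ then has cardinality
\begin{equation}\label{e:fibre}
\vol\{\nu\in\mathcal N:(\nu^{-1}\gamma\nu-\gamma)\Lambda'\subset\Lambda'\}.
\end{equation}

Let $\mathfrak n$ be the space of $E_v$-linear endomorphisms that strictly raise the filtration. Let $\mathfrak n^+$ and $\mathfrak n^-$ be its self-adjoint and skew-adjoint parts, so that $\mathfrak n^-=\mathrm{Lie}\,\mathcal N$. Give all three the integral structures defined by $\Lambda'$. As $E_v/F_v$ is unramified, $\mathfrak n^\pm\otimes E_v=\mathfrak n$ compatibly with these structures.

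Filter $\mathcal N$ and $\mathfrak n^+$ by distance from the block diagonal. On each graded piece, the map $\nu\mapsto\nu^{-1}\gamma\nu-\gamma$ is the invertible linear map $Y\mapsto[\gamma,Y]$, plus terms depending only on earlier pieces. Hence it is a bijection $\mathcal N\to\mathfrak n^+$ with constant Jacobian
\[
|\det(\mathrm{ad}\,\gamma\mid\mathfrak n)|_v=|D(\gamma)|_v^{1/2}.
\]
Here $|\cdot|_v$ on $E_v$ is the extension of the absolute value of $F_v$. So \eqref{e:fibre} equals $|D(\gamma)|_v^{-1/2}$.
\end{proof}

\subsection{Split places}
Let $v$ be split and $w\mid v$ in $E$. In the coordinates \eqref{e:coord}, the inclusion $X'_v\subset X_v$ becomes $H'=\GL_m(K_v)\subset H=\GL_N(F_v)$. Put $\kappa=\theta_w^2$, a character defining the cyclic algebra $K_v/F_v$. Define
\begin{equation}\label{e:conv}
f(h)=\int_H\Phi_v(zh)\overline{\Psi_v(z)}\,\theta_w(\det z)^{-1}dz,\qquad
f'(h)=\int_{H'}\Phi'_v(zh)\overline{\Psi'_v(z)}\,dz .
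\end{equation}
We have $\theta_v(\det g)=\theta_w(\det g_1\det g_2)$. Let $z_2\in H'$ be the coordinate of $y_2$. Its determinant is a norm from $K_v$, so $\theta_w(\det z_2)=1$. The substitution $z=g_2^{-1}z_2g_1$ gives
\[
O_v(y)=\int_{T_v\backslash H}f(g^{-1}\gamma g)\kappa(\det g)\,dg,\qquad
O'_v(y)=\int_{T_v\backslash H'}f'(g^{-1}\gamma g)\,dg .
\]

Thus matching of pairs is the usual matching of $f$ and $f'$ for cyclic automorphic induction \cite{HH,HI}. The usual transfer factor is $\Delta_v$ times the value of $\kappa$ on the product of the resultants of all unordered pairs of blocks. Since $\ell$ is odd, the Galois group permutes these pairs freely. The product is therefore a norm up to sign, and the extra factor is $1$.

For a representation $\delta$ of $H'$, let $I(\delta)$ be its local automorphic induction to $H$. Its parameter is induced from that of $\delta$ \cite{He}. When $K_v=F_v^\ell$, it is normalized parabolic induction. We use the following facts.
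\begin{enumerate}
\item[(T1)] If $K_v=F_v^\ell$, every $f$ matches its normalized constant term $f'$, and $\tr\delta(f')=\tr I(\delta)(f)$ for all irreducible $\delta$. This is parabolic descent, and includes archimedean $v$.
\item[(T2)] If $v\notin S$, every spherical $f$ matches the spherical $f'$ with $\hat f'(\delta)=\hat f(I(\delta))$. When $K_v$ is a field, this is Waldspurger's fundamental lemma \cite{W1}.
\item[(T3)] If $K_v$ is a field, every $f$ has a matching $f'$ \cite{W2}. For each irreducible tempered $\delta$ there is an invertible operator $A_\delta$ with $\tr\delta(f')=\tr(I(\delta)(f)A_\delta)$ for all matching $f,f'$ \cite{HH,HI}.
\end{enumerate}

\subsection{Test functions}\label{ss:test}
At each $v\in S$ we choose matching $f_v,f'_v$ with
\begin{equation}\label{e:nonzero}
\tr\tau_v(f'_v)\neq0,
\end{equation}
and write them in the form \eqref{e:conv}. Fix $u_0\in U$.

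\emph{Places in $S_0$.} Use (T1). At finite places every test function has the form \eqref{e:conv}. At archimedean places every test function is a finite sum of such functions, by the Dixmier--Malliavin theorem.

\emph{Places $u\in U\setminus\{u_0\}$.} The representation $I(\tau_u)$ is supercuspidal. Choose $f_u$ in its Bernstein block of the Hecke algebra with $\tr(I(\tau_u)(f_u)A_{\tau_u})\ne0$. By (T3), a matching $f'_u$ satisfies \eqref{e:nonzero}. It has trace zero on all irreducible tempered representations except the unramified twists of the Galois conjugates of $\tau_u$. Project $f'_u$ to the sum of their Bernstein blocks. This changes no tempered trace, so by Kazhdan's density theorem it changes no regular orbital integral.

Take $\Phi_u=f_u$. Define $\Psi_u$ by $\overline{\Psi_u(z)}\theta_w(\det z)^{-1}=e(z^{-1})$, where $e$ is an idempotent in the block with $e*f_u=f_u=f_u*e$. Do the same on $H'$, without $\theta_w$. Each of the four functions is fixed by right convolution with a supercusp form. Hence all four global theta series are cuspidal.

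\emph{The place $u_0$.} Start with $f,f'$ constructed as at the other places of $U$. Let $\Omega$ be a compact open set of monic irreducible polynomials of degree $N$ over $F_{u_0}$. Multiply $f$ and $f'$ by the characteristic function of the set of elements with characteristic polynomial in $\Omega$. The resulting functions $f_{u_0},f'_{u_0}$ still match.

The non-elliptic regular orbital integrals of the supercusp form $f'$ vanish. Almost every elliptic element of $H'$ has irreducible characteristic polynomial over $F_{u_0}$. So the Weyl integration formula and local integrability of characters give \eqref{e:nonzero} for large $\Omega$. Take $\Phi_{u_0}=f_{u_0}$ and $\Phi'_{u_0}=f'_{u_0}$. Let $\Psi_{u_0},\Psi'_{u_0}$ be the normalized characteristic functions of compact open subgroups under which these are bi-invariant.

\emph{Places outside $S$.} Take $\Psi_v=\one_{v,0}$ and $\Psi'_v=\one'_{v,0}$. At split places take $\Phi_v,\Phi'_v$ as in (T2), almost all equal to the unit. At inert places take the functions of Lemma \ref{l:FL}, with integers $k_v$ that are almost all zero.

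\subsection{The geometric identity}
\begin{lemma}\label{l:geom}
For these test functions,
\[
\int_{[G]}\Theta_\Phi(g)\overline{\Theta_\Psi(g)}\,\theta(\det g)\,dg=\int_{[G']}\Theta_{\Phi'}(g)\overline{\Theta_{\Psi'}(g)}\,dg .
\]
\end{lemma}

\begin{proof}
Expand the left side over the $G(F)$-orbits of pairs $(x_1,x_2)\in X(F)^2$. By the choice at $u_0$, the only pairs that occur are those for which $\gamma=x_2^{-1}x_1$ has characteristic polynomial irreducible over $E$. The same holds on the right side.

For such a pair, $M=F[\gamma]$ is a field of degree $N$ not containing $E$. The space $V$ is a line over $ME=E[\gamma]$. The stabilizer $T$ is the norm-one torus of $ME/M$, so $T(F)\backslash T(\A)$ is compact. The orbit contributes
\begin{equation}\label{e:orbit}
\int_{T(F)\backslash T(\A)}\theta(\det t)\,dt\;\int_A\int_{T(\A)\backslash G(\A)}\Phi(x_1\cdot ag)\overline{\Psi(x_2\cdot g)}\,\theta(\det g)\,dg\,da .
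\end{equation}

The expansion converges absolutely. The product formula for $\det\gamma$ confines $a$ to a compact set, so only finitely many characteristic polynomials occur. The orbits with a given polynomial are indexed by $M^\times/\Nm(ME)^\times$. Outside a finite set of places, the existence of a self-dual $\gamma$-stable lattice forces the class to be locally trivial. By the Hasse norm theorem, only finitely many orbits meet the support. They are closed, so the integrands in \eqref{e:orbit} are compactly supported. The same argument applies to $G'$.

By Hilbert's Theorem 90, $T(\A)$ consists of the elements $z/\bar z$ with $z\in\A_{ME}^\times$. We have
\[
\theta(\det(z/\bar z))=\theta(\Nm_{ME/E}z)^2 .
\]
Since $\theta$ has odd order, the first factor in \eqref{e:orbit} vanishes unless $L$ embeds in $ME$ over $E$. When it does, conjugation of $ME/M$ restricts to a reflection of $L/F$, so $K$ embeds in $M$. Conversely, an embedding of $K$ in $M$ gives one of $L$ in $ME$. The $F$-embedding $K\to M$ is unique: two distinct embeddings would generate a copy of $L$, and $M$ does not contain $E$.

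For a contributing orbit, this embedding makes $V$ an $L$-vector space. After translating by $G(F)$, we may assume that this is the given $L$-structure. The elements of $K\subset F[\gamma]$ are self-adjoint for $x_1$ and $x_2$, so the pair lies in $X'(F)^2$. Conversely, take a pair in $X'(F)^2$ with characteristic polynomial irreducible over $E$. The field $E[\gamma]$ is its own centralizer, so it contains $L$. By uniqueness of the embedding, an element of $G(F)$ carrying one such pair to another commutes with $K$, and so lies in $G'(F)$.

The contributing orbits on the two sides are thus in bijection, and have the same stabilizers. Finally, $\Delta_v$ is invariant under scalars, and $\prod_v\Delta_v(\gamma)=1$ because $D(\gamma)$ and $\det\gamma$ lie in $F^\times$. Local matching now shows that corresponding terms are equal.
\end{proof}

\subsection{The spectral identity}
Apply Proposition \ref{p:period} to $E/F$ and to $L/K$, extending $\lambda$ linearly. Lemma \ref{l:geom} becomes
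\begin{equation}\label{e:spec}
\sum_\Pi a_\Pi\lambda_\Pi(\Phi)=\sum_{\Pi'}a'_{\Pi'}\lambda_{\Pi'}(\Phi'),
\end{equation}
where
\[
a_\Pi=\langle(\theta\circ\det)\,\Theta^\Pi_{\Phi^0},\Theta_\Psi\rangle,\qquad
a'_{\Pi'}=\langle\Theta^{\Pi'}_{\Phi'^0},\Theta_{\Psi'}\rangle .
\]
The sums run over the cuspidal base changes from $F$ to $E$, and from $K$ to $L$, that are unramified outside $S$. The coefficients do not depend on the choices outside $S$. They are absolutely summable by the Cauchy--Schwarz inequality. By \eqref{e:HS} and \eqref{e:nonzero},
\[
a'_{\tau_L}\ne0 .
\]
Also, if $a'_{\Pi'}\ne0$, then $\Pi'$ is regular supercuspidal above $U\setminus\{u_0\}$, so $\AI_{L/E}(\Pi')$ is cuspidal.

Fix the integers $k_v$, and vary the spherical functions at the split places outside $S$. By (T2), each side of \eqref{e:spec} is the integral of their Satake transform against a finite atomic measure. These measures live on the compact product of the unramified unitary duals of the groups $\GL_N(F_v)$. Their atoms are the parameters of the $\Pi$, and of the $\AI_{L/E}(\Pi')$. By the Stone--Weierstrass theorem the two measures are equal.

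Consider the atom given by $\Pi_0=\AI_{L/E}(\tau_L)$. By a theorem of Ramakrishnan \cite{R2}, a cuspidal representation over $E$ is determined by its components at almost all places split over $F$. So only $\Pi_0$ contributes on the left. On the right, a contributing $\Pi'$ has $\AI_{L/E}(\Pi')=\Pi_0$, so it is a conjugate of $\tau_L$. The stabilizer of $\tau_L$ in $\Gal(L/F)$ is the self-normalizing subgroup $\Gal(L/K)$. This subgroup also fixes $\Pi'$, so $\Pi'=\tau_L$. Therefore
\[
a_{\Pi_0}\lambda_{\Pi_0}(\Phi)=a'_{\tau_L}\lambda_{\tau_L}(\Phi').
\]
Taking unit functions outside $S$ gives $a_{\Pi_0}=a'_{\tau_L}\ne0$. Hence $\lambda_{\Pi_0}(\Phi)=\lambda_{\tau_L}(\Phi')$ for all choices of the $k_v$.

Let $\pi$ be a descent of $\Pi_0$. For inert $v$ put $p_v(Z)=P(\pi_v,Z)^{-1}$ and $b_v(Z)=P(\tau_v,Z)^{-1}$. Apply \eqref{e:tam} at $v$ and at each place of $K$ above $v$. It shows that $\hat\Phi_v(\pi_v)$ and $\hat\Phi'_v(\tau_v)$ are the coefficients of $Z^{k_v}$ in $p_v$ and in $b_v$. The quadratic twists replace $Z$ by $-Z$. Denote even and odd parts by superscripts $+$ and $-$. Taking one nonzero $k_v$, and then two, gives
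\[
p_v^+=b_v^+,\qquad p_v^-(Z)\,p_{v'}^-(Z')=b_v^-(Z)\,b_{v'}^-(Z')\quad(v\ne v').
\]

The relation $\pi_E=\AI_{L/E}(\tau_L)$ gives $p_v(Z)p_v(-Z)=b_v(Z)b_v(-Z)$. Together with the first identity, this yields $p_v^-=\pm b_v^-$. By the second identity, the sign is the same for all $v$ with $b_v^-\neq0$. Replacing $\pi$ by $\pi\otimes\eta$ if necessary, we get $p_v=b_v$ for all inert $v$. This proves Proposition \ref{p:core}.\qed

\section{Removing the ramification hypotheses}

We use the familiar device of an auxiliary solvable base change, as in \cite{Ha}.

\begin{lemma}\label{l:tower}
Let $B$ and $Y$ be disjoint finite sets of places of $F$, with $B$ containing the archimedean places. Let $\mathcal C$ be a finite set of cuspidal representations over $L$. There is a tower $F\subset F_1\subset F'$ of cyclic extensions, of degrees $2$ and $\ell$, such that:
\begin{itemize}
\item $F'$ is totally imaginary and linearly disjoint from $L$ over $F$;
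\item the places in $Y$ split completely in $F'$;
\item the places of $F'$ above $B$ split completely in $LF'$;
\item the members of $\mathcal C$ remain cuspidal and distinct over $LF'$.
\end{itemize}
\end{lemma}

\begin{proof}
Choose $F_1\ne E$ totally imaginary, split at $Y$, and with completion $E_v$ at every finite $v\in B$ that does not split in $E$. The decomposition groups of $LF_1/F_1$ above $B$ then have order $1$ or $\ell$. By the Grunwald--Wang theorem, there is a cyclic extension $F'/F_1$ of degree $\ell$ that realizes these local extensions and splits above $Y$. It is disjoint from $LF_1$, because the dihedral group has no quotient of order $\ell$.

There are infinitely many choices at each step. The last condition can fail at a step only if $\Pi_1\otimes\chi\simeq\Pi_2$, where $\Pi_1,\Pi_2$ are members of the current finite set, possibly equal, and $\chi$ is the pullback of a nontrivial character of that step. A cuspidal representation has finitely many self-twists, so this excludes only finitely many choices.
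\end{proof}

\begin{prop}\label{p:AIsc}
Let $K/F$ be as in Theorem \ref{B}. Let $\tau$ be a cuspidal representation of $\GL_m(\A_K)$ that is regular supercuspidal at two auxiliary places. Then $\AI_{K/F}(\tau)$ exists and is cuspidal. At every place $v$ that splits completely in $L$, its component is $\boxplus_{w\mid v}\tau_w$.
\end{prop}

\begin{proof}
The cuspidal representation $\AI_{L/E}(\tau_L)$ is $\Gal(E/F)$-invariant. Let $\pi$ and $\pi\otimes\eta$ be its descents. Both have the stated components at completely split places, and both have the correct Satake parameters at almost all split places.

Let $u_0,u_1$ be the two auxiliary places. Let $B$ consist of the archimedean places, those of residue characteristic at most $N$, and those other than $u_0,u_1$ above which $L$ or $\tau$ ramifies. Given a finite set $Y$ of inert places outside $B$, apply Lemma \ref{l:tower} to $B$ and $Y\cup\{u_0,u_1\}$.

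Then $\tau_{KF'}$ satisfies the hypotheses of Proposition \ref{p:core} over $F'$. The descent supplied by that proposition is $\pi_{F'}$ or $(\pi\otimes\eta)_{F'}$. Since $Y$ splits completely in $F'$, one of $\pi$ and $\pi\otimes\eta$ has the correct parameters throughout $Y$. As $Y$ is arbitrary, one of the two is correct at all inert places outside $B$.
\end{proof}

\section{A converse theorem with supercuspidal twists}

The next lemma is a variant of the converse theorem of Cogdell and Piatetski-Shapiro \cite{CPS1}, and we follow their method. A completed $L$-function is \emph{nice} if it and its dual are entire, are bounded in vertical strips, and satisfy the standard functional equation.

\begin{lemma}\label{l:conv}
Let $k$ be a number field and $n\ge2$. Let $\Sigma$ be an irreducible admissible generic representation of $\GL_n(\A_k)$. Assume that its central character is automorphic and that its Euler product converges in a half-plane. Let $U$ be a nonempty finite set of finite places, and for $u\in U$ fix a unitary supercuspidal representation $\delta_u$ of $\GL_{n-1}(k_u)$.

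Suppose that $L(s,\Sigma\times\tau)$ is nice for every cuspidal $\tau$ on $\GL_{n-1}(\A_k)$ whose component at each $u\in U$ is an unramified twist of $\delta_u$. Then some isobaric automorphic representation has the same Satake parameter as $\Sigma$ at every finite place outside $U$ where $\Sigma$ is unramified.
\end{lemma}

\begin{proof}
Embed $H=\GL_{n-1}$ in the upper left corner of $\GL_n$. Let $Q$ be the standard parabolic subgroup of type $(n-1,1)$, and $\bar Q$ its opposite. Let $N_j$ be the upper unipotent subgroup of $\GL_j$. For $\xi\in\Sigma$, with $\psi$-Whittaker function $W_\xi$, put
\[
\mathcal U_\xi(g)=\sum_{h\in N_{n-1}(k)\backslash H(k)}W_\xi(hg),\qquad
\mathcal V_\xi(g)=\sum_{h\in N_{n-1}(k)\backslash H(k)}W_\xi\Bigl(\begin{pmatrix}0&1\\1_{n-1}&0\end{pmatrix}hg\Bigr).
\]
We recall the following from \cite[\S6]{CPS1}. These functions have uniform moderate growth. They are left invariant under $Q(k)$ and $\bar Q(k)$ respectively. The Whittaker coefficient of $\mathcal U_\xi$ is $W_\xi$. If $\tau$ is cuspidal and $L(s,\Sigma\times\tau)$ is nice, then unfolding, the local functional equations and Mellin inversion give
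\begin{equation}\label{e:slice}
\int_{H(k)\backslash\{h\in H(\A_k):\,|\det h|=t\}}(\mathcal U_\xi-\mathcal V_\xi)(h)\,\varphi(h)\,dh=0\qquad(\varphi\in\tau,\ t>0).
\end{equation}

For $u\in U$, take a $\psi_u$-Whittaker function of $\delta_u^\vee$ with value $1$ at the identity, and cut it off to $|\det|_u=1$. The result is compactly supported modulo $N_{n-1}(k_u)$. It is an average of unramified twists of the original function, so it lies in the Bernstein block of $\delta_u^\vee$. By the Gelfand--Kazhdan theorem on Kirillov models, it is the restriction to $H(k_u)$ of some $W_{\xi_u}$. Project $\xi_u$ to that block for the action of $H(k_u)$; this does not change the restriction. Then $\xi_u$ is fixed by an idempotent supercusp form in that block, supported on $|\det|_u=1$.

Fix $\xi_U=\bigotimes\xi_u$, and let $\xi=\xi_U\otimes\xi^U$. The restriction of $\mathcal U_\xi-\mathcal V_\xi$ to $H(\A_k)$ is cuspidal. If $\tau$ does not have the prescribed components on $U$, then \eqref{e:slice} holds by the choice of $\xi_U$. For all other cuspidal $\tau$ it holds by hypothesis. So the restriction vanishes, and $\mathcal U_\xi(1)=\mathcal V_\xi(1)$ for every $\xi^U$. By continuity this includes vectors that are merely smooth at infinity.

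Let $C\subset\prod_{u\in U}\GL_n(k_u)$ be a product of principal congruence subgroups of positive level that fixes $\xi_U$. We have shown that
\[
\mathcal U_\xi=\mathcal V_\xi\quad\text{on }\mathcal G=C\times\GL_n(\A_k^U).
\]
Every element of $\GL_n(k)\cap\mathcal G$ factors as
\[
\begin{pmatrix}a&b\\c&d\end{pmatrix}=\begin{pmatrix}a-bd^{-1}c&b\\0&d\end{pmatrix}\begin{pmatrix}1_{n-1}&0\\d^{-1}c&1\end{pmatrix},
\]
with factors in $Q(k)\cap\mathcal G$ and $\bar Q(k)\cap\mathcal G$. So $\mathcal U_\xi|_{\mathcal G}$ is left invariant under $\GL_n(k)\cap\mathcal G$. By weak approximation, $\GL_n(\A_k)=\GL_n(k)\mathcal G$. Hence $\mathcal U_\xi|_{\mathcal G}$ extends uniquely to a left $\GL_n(k)$-invariant function $\varphi_\xi$.

Choose a nonzero $\xi^U$ that is finite under a maximal compact subgroup at infinity, and spherical wherever $\Sigma^U$ is unramified. As a function of the archimedean variable, $\varphi_\xi$ is a translate of $\mathcal U_\xi$, so it is an automorphic form. It has the Hecke eigenvalues of $\Sigma$ at the unramified places outside $U$.

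It is also nonzero. Indeed, $W_\xi(g)\ne0$ for some $g\in\GL_n(\A_k^U)$. Since $N_n(\A_k)=N_n(k)(N_n(\A_k)\cap\mathcal G)$, the Whittaker integral of $\mathcal U_\xi$ at $g$ involves only its values on $\mathcal G$.

Take an irreducible quotient of the representation generated by $\varphi_\xi$. By \cite{La2}, some isobaric representation has the same Satake parameters.
\end{proof}

\section{Proof of Theorem \ref{B}}

\subsection*{Base change in a special case}
The case $n=1$ is composition with the norm, so let $n\ge2$. Suppose first that $F$ is totally imaginary, that $L/F$ is everywhere unramified, and that $\pi$ ramifies only at places split completely in $L$. In this step $\pi$ may be any isobaric sum of unitary cuspidal representations.

For $w\mid v$, put $\Sigma_w=\pi_v$ if $v$ splits completely in $L$. Otherwise let $\Sigma_w$ be unramified with parameter $t(\pi_v)^{f(w/v)}$; it is generic by the Jacquet--Shalika bound. Choose two auxiliary places for $m=n-1$, and unitary regular supercuspidals $\delta_u$ at the two places of $K$ above them. We verify the hypothesis of Lemma \ref{l:conv} for $\Sigma=\bigotimes\Sigma_w$ over $K$.

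Let $\tau$ be one of the twisting representations. Proposition \ref{p:AIsc} gives a cuspidal $\mathcal I=\AI_{K/F}(\tau)$. Let $R_v$ be the sum of the inductions to $F_v$ of the parameters of the $\tau_w$, $w\mid v$. Let $B$ be the finite set of places at which $R_v$ is not the parameter of $\mathcal I_v$. No place of $B$ splits completely in $L$. So every $v\in B$ is finite, and $\pi_v$ is unramified there.

We claim that $\mathcal I_v$ and $R_v$ have the same standard $L$- and $\varepsilon$-factors. The characters $\det R_v$ form a Hecke character, which must be the central character of $\mathcal I$. For any Hecke character $\chi$ of $F$, compare the functional equations of $\mathcal I\otimes\chi$ and $\tau\otimes(\chi\circ\Nm)$. This gives
\[
\prod_{v\in B}\gamma(s,\mathcal I_v\otimes\chi_v,\psi_v)=\prod_{v\in B}\gamma(s,R_v\otimes\chi_v,\psi_v).
\]
Choose $\chi$ unramified at a given $v\in B$ and highly ramified at the other places of $B$. At those other places the factors depend only on the dimension and determinant \cite[\S4]{De}, so they cancel. Hence $\gamma(s,\mathcal I_v,\psi_v)=\gamma(s,R_v,\psi_v)$.

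The representations $\mathcal I_v$ and $\tau_w$ are unitary and generic. So their $L$-factors, and those of their duals, have poles only in $\mathrm{Re}\,s<1/2$. There is thus no cancellation between numerator and denominator in either $\gamma$-factor. This proves the claim, and the same claim for the duals.

For $v\in B$, the Rankin--Selberg factors with the unramified $\pi_v$ are products of shifts of standard factors. Therefore
\[
L(s,\Sigma\times\tau)=L(s,\pi\times\mathcal I),
\]
and likewise for the duals and the global $\varepsilon$-factors. The right side is nice \cite{CPS2}, since $\mathcal I$ is cuspidal of rank $(n-1)\ell>n$. Lemma \ref{l:conv} now gives $\pi_K$. Varying the auxiliary places shows that it has the correct parameter above every finite place where $\pi$ is unramified.

\subsection*{Base change in general}
Put $\pi_L=(\pi_E)_L$. Let $\mathcal C$ be its set of cuspidal summands, which is stable under $\Gal(L/K)$. Let $\mathcal D$ be the finite set of isobaric representations over $K$ whose base change to $L$ is $\pi_L$. Let $B$ consist of the archimedean places and those where $L$ or $\pi$ ramifies.

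Given a finite set $Y$ disjoint from $B$, take $F'$ from Lemma \ref{l:tower}. By the special case, $\pi_{F'}$ has a base change $\Sigma'$ to $KF'$. The base change of $\Sigma'$ to $LF'$ is $(\pi_L)_{LF'}$.

We claim that $\Sigma'$ is the base change of a member of $\mathcal D$. Each cuspidal summand of $\Sigma'$ is either induced from $\Pi_{LF'}$ or is a descent of $\Pi_{LF'}$, for some $\Pi\in\mathcal C$. In the first case it is the base change of $\AI_{L/K}(\Pi)$. In the second case $\Pi$ is $\Gal(L/K)$-invariant, because members of $\mathcal C$ remain distinct over $LF'$. The summand is then the base change of one of the two descents of $\Pi$. The isobaric sum of these representations over $K$ lies in $\mathcal D$, again by distinctness. This proves the claim.

Since $Y$ splits completely in $F'$, this member of $\mathcal D$ has the correct parameters above $Y$. As $\mathcal D$ is finite and $Y$ is arbitrary, one member is correct above all places outside $B$. This proves (i).

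\subsection*{Automorphic induction}
Let $\tau$ be cuspidal over $K$, and let $\sigma$ generate $\Gal(L/E)$. There are three cases.

If $\tau_L$ is not cuspidal, then $\tau=\AI_{L/K}(\mu)$ for some $\mu$. Take $\AI_{E/F}(\AI_{L/E}(\mu))$.

Suppose that $\tau_L$ is cuspidal and $\sigma$-invariant. Its $\ell$ descents to $E$ are permuted by $\Gal(E/F)$. As $\ell$ is odd, one of them is fixed, and so has the form $\pi_E$. By (i), $\pi_K$ exists, and it is a descent of $\tau_L$. After twisting $\pi$ by $\eta$ if necessary, $\pi_K=\tau$. By \eqref{e:perm}, we may take the isobaric sum of $\pi$ and the $\AI_{E/F}(\pi_E\otimes\theta^j)$ for $1\le j\le r$.

In the remaining case $\AI_{L/E}(\tau_L)$ is cuspidal. Let $\pi$ be a descent to $F$. It is correct at almost all split places. The base change of $\pi_K$ to $L$ is the sum of the $\ell$ distinct conjugates of $\tau_L$. The group $\Gal(L/K)$ fixes $\tau_L$ and interchanges $\tau_L^{\sigma^j}$ with $\tau_L^{\sigma^{-j}}$. So, after twisting $\pi$ by $\eta$ if necessary,
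\[
\pi_K=\tau\boxplus\AI_{L/K}(\tau_L^{\sigma})\boxplus\dots\boxplus\AI_{L/K}(\tau_L^{\sigma^r}).
\]
For almost every inert $v$, compare Satake parameters at the place of $K$ of degree one over $v$. The left side gives $P(\pi_v,Z)$. On the right, $\tau$ gives the factor of $P(\tau_v,Z)$ at that place. The other $r$ terms give the factors at the $r$ places of degree two in \eqref{e:inert}. Thus $P(\pi_v,Z)=P(\tau_v,Z)$, which proves (ii).

In every case the lift is an isobaric sum of unitary cuspidal representations.\qed

\section{Artin representations}\label{s:artin}

Call a virtual character $\chi$ of $\Gal(\bar F/F)$ \emph{virtually automorphic} if there are distinct cuspidal $\pi_i$ and integers $n_i$ such that
\[
\chi(\mathrm{Fr}_v^k)=\sum_in_i\tr t(\pi_{i,v})^k
\]
for almost all $v$ and all $k\ge1$. Such characters form a group. By \cite{AC} and Theorem \ref{B}(ii), the property is preserved by induction along cyclic extensions of prime degree and along the extensions of Theorem \ref{B}. The following observation is standard; compare \cite[Ch.~3, \S7]{AC}.

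\begin{lemma}\label{l:virt}
An irreducible Artin representation $\rho$ with virtually automorphic character is automorphic.
\end{lemma}

\begin{proof}
For large $S$ we have $L^S(s,\rho\otimes\rho^\vee)=\prod_{i,j}L^S(s,\pi_i\times\pi_j^\vee)^{n_in_j}$. The left side has a simple pole at $s=1$. By \cite{JS,Sh}, the right side has a pole of order $\sum n_i^2$. So exactly one $n_i$ is nonzero, and it is $\pm1$. Comparing the degrees of one Euler factor shows that it is $+1$.
\end{proof}

\begin{cor}\label{c:descent}
Let $K/F$ be as in Theorem \ref{B}, with associated quadratic extension $E$. Let $\rho$ be an irreducible Artin representation over $F$. If the restrictions $\rho_E$ and $\rho_K$ are automorphic, then so is $\rho$.
\end{cor}

\begin{proof}
By \eqref{e:perm}, $\rho=\Ind_K^F\rho_K-\sum_{j=1}^r\Ind_E^F(\rho_E\otimes\theta^j)$. Apply Lemma \ref{l:virt}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
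The hypothesis on the image passes to subgroups and quotients. Let $\Gamma$ be a group satisfying it, and let $\Gamma_1$ be a maximal subgroup.

The image of $\Gamma$ acting on $\Gamma/\Gamma_1$ is a primitive solvable permutation group. It has the form $W\rtimes H$, where $W$ is elementary abelian and is the Fitting subgroup, and $H$ acts faithfully and irreducibly on $W$. By hypothesis, $H$ is an elementary abelian $2$-group. So either $H=1$ and $|W|$ is prime, or $H=\{\pm1\}$ and $|W|$ is an odd prime.

Thus every step in a maximal chain of subgroups corresponds to a cyclic extension of prime degree, or to an extension as in Theorem \ref{B}. Every monomial character is therefore virtually automorphic. By Brauer's induction theorem, so is every character. Apply Lemma \ref{l:virt} to each irreducible constituent.

In a supersolvable group of order $2^a3^b$, the chief factors have order $2$ or $3$. The Fitting subgroup is the intersection of their centralizers, so the quotient by it is an elementary abelian $2$-group.
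\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{Imprimitive representations.} If $\rho$ is induced from a quadratic extension, apply \cite{La1,Tu,AC}. Otherwise an imprimitive $\rho$ permutes four lines $\C e_i$ through $A_4$ or $S_4$.

The $A_4$ case is due to Wang \cite{Wa}, extending Martin \cite{M2}. For completeness we give a short version of their argument. Let $F_3/F$ be the cyclic cubic resolvent. The restriction $\rho_{F_3}$ is irreducible and is induced through two quadratic extensions, so it is automorphic. Choose its descent $\pi$ to have central character $\det\rho$.

We have $\bigwedge^2\rho=\Ind_{F_3}^F\mu$, where $\mu$ is the monomial representation on $\langle e_1\wedge e_2,e_3\wedge e_4\rangle$. It satisfies $\mu^\vee\otimes\det\rho\simeq\mu$. No constituent of $\mu$ is $\Gal(F_3/F)$-invariant. An invariant character would occur three times in $\bigwedge^2\rho_{F_3}$, contradicting Schur's lemma. If $\mu$ itself were invariant, then $\mathrm{Ad}^0\rho_{F_3}=\bigwedge^2(\bigwedge^2\rho_{F_3})\otimes(\det\rho)^{-1}$ would contain $\mu\otimes\mu^\vee$, again contradicting Schur's lemma. So the automorphic representation attached to $\bigwedge^2\rho_{F_3}$ has a unique isobaric descent. Hence Kim's lift $\bigwedge^2\pi$ \cite{Ki} corresponds to $\bigwedge^2\rho$.

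At almost every $v$ inert in $F_3$, the element $g=\rho(\mathrm{Fr}_v)$ has eigenvalues $a,b,b\omega,b\omega^2$, with $\omega$ a primitive cube root of unity. The classes $t=t(\pi_v)$ and $g$ have the same cube, determinant and exterior square. By the isogeny $\mathrm{SL}_4\to\mathrm{SO}_6$, the last two conditions make $t$ conjugate to a scalar multiple of $g$ or of $g^{-1}$. So $t$ has three eigenvalues $c,c\omega,c\omega^2$. Comparing cubes gives $c^3=b^3$. Comparing determinants then gives $t\sim g$. This settles the $A_4$ case.

In the $S_4$ case, let $E$ and $K$ be the quadratic and cubic resolvent fields. Since $\rho$ is not induced from $E$, the restriction $\rho_E$ is irreducible. It is automorphic by the $A_4$ case. Over $K$ the four lines are permuted through a $2$-group, so $\rho_K$ is induced from a character through two quadratic extensions. Corollary \ref{c:descent} with $\ell=3$ shows that $\rho$ is automorphic.

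\smallskip
\emph{Primitive representations.} Let $\Gamma$ be the image, $\bar\Gamma$ the projective image, and $W$ the image in $\bar\Gamma$ of the Fitting subgroup of $\Gamma$. Every normal abelian subgroup of $\Gamma$ is central. The structure theory of such solvable groups \cite[\S1]{MW} shows that $W$ is a symplectic $\mathbb F_2$-space of dimension $2$ or $4$ under the commutator pairing. It also shows that $H=\bar\Gamma/W$ acts faithfully and completely reducibly on $W$.

If $\dim W=2$, then $\bar\Gamma\subset S_4$. An irreducible four-dimensional representation has projective image of order at least $16$. So $\bar\Gamma=S_4$, and $\rho$ is reducible on the preimage of $A_4$. Then $\rho$ is induced, a contradiction.

Hence $W=2^4$, its preimage acts irreducibly, and $H\subset\mathrm{Sp}_4(\mathbb F_2)\simeq S_6$ has no nontrivial normal $2$-subgroup. Also $H\ne1$, since nilpotent groups are monomial. A minimal normal subgroup of $H$ is thus a $3$-group or $C_5$.

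Suppose it is a $3$-group. The normalizer of a nontrivial $3$-subgroup of $S_6$ lies in the normalizer $S_3\wr C_2$ of a Sylow $3$-subgroup. In $\mathrm{Sp}_4(\mathbb F_2)$ this is the stabilizer of a decomposition $W=W_1\perp W_2$. The preimages of $W_1$ and $W_2$ span two commuting copies of $M_2(\C)$, which $\Gamma$ permutes. So $\Gamma\subset(\GL_2\otimes\GL_2)\rtimes C_2=\mathrm{GO}_4(\C)$, and \cite{R1} applies.

Otherwise $H$ is $C_5$, $D_{10}$ or $F_{20}$. Since $C_5$ has no nonzero fixed vector in $W$, the Frattini argument gives $\bar\Gamma=2^4\rtimes H$.

Let $H=C_5$. The preimage of $W$ has commutator subgroup $\{\pm1\}$, so it acts on $\bigwedge^2\rho$ through an abelian quotient. The irreducible constituents of $\bigwedge^2\rho$ therefore have dimension $1$ or $5$, and one of them is a line. Thus $\Gamma\subset\mathrm{GSp}_4(\C)$, and Martin's theorem \cite[Theorem 1]{M1} applies.

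Let $H=D_{10}$, and let $E$ and $K$ be the quadratic and a quintic subfield of the corresponding extension of $F$. The restriction $\rho_E$ is irreducible with projective image $2^4\rtimes C_5$, so it is automorphic by the previous paragraph. The projective image of $\rho_K$ is a $2$-group. Its image is therefore nilpotent, and it is automorphic by \cite{AC}. Corollary \ref{c:descent} with $\ell=5$ shows that $\rho$ is automorphic.

Finally, if $H=F_{20}$, the preceding argument applies over the quadratic extension corresponding to $D_{10}\subset F_{20}$.

The passage from automorphy to holomorphy of $L(s,\rho)$ is standard; see \cite[\S2]{M1}.
\end{proof}

\end{document}
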